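\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{Theorem}{\bf Theorem}[section]
\newtheorem{Lemma}{\bf Lemma}[section]
\newtheorem{Proposition}{\bf Proposition}[section]
\newtheorem{Remark}{\bf Remark}[section]
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\begin{document}

\title{Regularity up to self-contact for the plane Stokes flow driven by surface tension in the critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quasistationary Stokes flow of a plane viscous drop driven by surface tension. The initial drop is simply connected, has area $\pi R^2$, and is not assumed to be close to a disc. We show that the problem is well-posed in the critical Besov spaces $B^{1+1/q}_{q,1}$, $1<q<\infty$, and that the free boundary satisfies analytic bounds which depend only on $R$ and the time. As a consequence, either the boundary runs into itself before the time $8R$, at a double point or an inward cusp, or the solution exists globally in time and tends exponentially to a disc. Each of these cases occurs.
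\end{abstract}

\section{Introduction}
We consider the free boundary problem for the Stokes system with surface tension,
\begin{equation}\label{eq:P}
\left\{
\begin{array}{ll}
{\rm div}\,\Sigma=0,\quad {\rm div}\,u=0 & \mbox{in }\Omega(t),\quad t>0,\vspace{3pt}\\
\Sigma n=-\kappa n,\quad v_n=u\cdot n & \mbox{on }\partial\Omega(t),\quad t>0,\vspace{3pt}\\
\Omega(0)=\Omega_0,&
\end{array}
\right.
\end{equation}
where $\Omega(t)\subset\mathbb R^2=\mathbb C$ is a bounded Jordan domain and $\Sigma:=\nabla u+(\nabla u)^T-pI$. Here $n$ is the outer unit normal, $\kappa$ is the curvature, taken positive for a disc, and $v_n$ is the normal velocity of $\partial\Omega(t)$. The field $u$ is determined up to an infinitesimal rigid motion, so $\Omega(t)$ can be determined only up to congruence. The purpose of this paper is to find out, for arbitrary initial shapes, which singularities can appear and how the solutions behave for large time.
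\vspace{5pt}

The problem \eqref{eq:P} is the standard model of viscous sintering and of the coalescence of very viscous drops. Hopper \cite{H} and Richardson \cite{R1,R2} found families of exact solutions with rational Riemann maps. These were explained through evolution equations for moments by Cummings, Howison and King \cite{CHK} and by Crowdy and Tanveer \cite{CT}. The relation to the Loewner-Kufarev equation was studied by Klein Obbink \cite{KO}. For general data the following are known.
\begin{itemize}
\item[(i)] Local-in-time solutions exist uniquely for analytic data (Prokert \cite{P}) and in Sobolev spaces of high order (G\"unther and Prokert \cite{GP}), and the boundary is analytic for positive time (see \cite{A,EP}). For a fluid bounded by a graph, Matioc and Prokert \cite{MP} treated the subcritical spaces $H^s$ with $s>3/2$.
\item[(ii)] If $\Omega_0$ is close to a disc, then the solution is global and tends exponentially to a disc (see \cite{FR,GP,P}).
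\end{itemize}
Far from the disc, singularities are expected. Jeong and Moffatt \cite{JM} showed that a forced free surface can have exponentially large curvature, and Richardson \cite{R2} found exact solutions of \eqref{eq:P} which pass through a cusp. To our knowledge, it has remained open whether a general solution can form a corner, pinch off, or lose its regularity in some other way while the boundary stays away from itself, and whether every global solution tends to a disc.

One difficulty is that the problem is critical. The linearization at the unit disc is $\partial_t\phi+\frac12(-\partial_\theta^2)^{1/2}\phi=0$. The dissipation is thus that of the Poisson semigroup, and the nonlinear terms have the same order. The perimeter, which is the natural energy, controls no scaling invariant norm. The same balance of derivatives appears in the Hamilton-Jacobi equation
$$
\partial_tv+(-\Delta)^{1/2}v=|\nabla v|^m .
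$$
Iwabuchi and Kawakami \cite{IK} solved this equation for small data in $\dot B^1_{\infty,1}$. Their key idea is that, in Besov spaces with summation index one, the Poisson semigroup recovers a full derivative in $L^1$ with respect to time, while the nonlinearity can be estimated by finite differences. (This type of maximal regularity goes back to \cite{DG}. See \cite{M,Ng} for critical Besov spaces in the Muskat problem.)
\vspace{5pt}

In this paper we use the idea of \cite{IK} twice, in the time variable and in the variable normal to the boundary, and solve \eqref{eq:P} for large data in critical Besov spaces. The $L^1$ gain of one derivative makes the associated Loewner flow Lipschitz up to the boundary, and this flow transports the moments of \cite{CHK,CT}. The global part needs two further observations. First, the flow maps the whole disc into a compact subset whose size depends only on the area and the time. Second, the Riemann map can be recovered from the moments with bounds of the same kind. Together they answer the questions above.
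\vspace{5pt}

We fix some notation. Let $\D$ be the unit disc with variable $\zeta=\rho e^{i\theta}$, and let $\T:=\partial\D$. On $\T$ we put $\partial:=\partial_\theta$ and $\Lambda:=H\partial=(-\partial^2)^{1/2}$, where $H$ is the Hilbert transform. We denote by $E$ the harmonic extension to $\D$. For a fixed $q\in(1,\infty)$ we put
$$
X:=B^{1/q}_{q,1}(\T),\qquad X^m:=B^{m+1/q}_{q,1}(\T).
$$
For a real function $\phi\in X$, set
$$
f[\phi](\zeta):=\int_0^\zeta\exp\big(E\phi+iEH\phi\big)\,d\zeta .
$$
Then $f[\phi]$ is holomorphic in $\D$, belongs to $C^1(\overline\D)$, and satisfies $\log|f[\phi]'|=\phi$ on $\T$. We call a holomorphic function in $C^1(\overline\D)$ an {\it embedding} if it is injective and has no critical point on $\overline\D$. A {\it smooth solution} is a $C^\infty$ family of smooth Jordan domains which satisfies the first two lines of \eqref{eq:P} with $u$ and $p$ smooth up to the boundary. Finally, for $R>0$ we put
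\begin{equation}\label{eq:D}
D(t):=\left\{
\begin{array}{ll}
64R^2/t^2 & \mbox{if}\quad 0<t\le4R,\vspace{3pt}\\
4e^{2-t/(2R)} & \mbox{if}\quad t\ge4R,
\end{array}\right.
\qquad r(t):=\tanh\frac{D(t)}2<1 .
\end{equation}

Our main result reads as follows.
\begin{Theorem}\label{T1}
Let $1<q<\infty$, and let $\phi_0\in X$ be real. Assume that $f[\phi_0]$ is an embedding, and let $\pi R^2$ be the area of $\Omega_0:=f[\phi_0](\D)$.
\begin{itemize}
\item[\rm(i)] There exist $T_*\in(0,\infty]$ and
$$
\phi\in C([0,T_*);X)\cap L^1_{\rm loc}([0,T_*);X^1),\qquad\phi(0)=\phi_0,
$$
such that $f(t):=f[\phi(t)]$ is an embedding and $\Omega(t):=f(\D,t)$ is a smooth solution on $(0,T_*)$. If a smooth solution $\tilde\Omega(t)$ on $(0,T)$ has Riemann maps $\tilde f(t)$ with $\log|\tilde f'(t)|\to\phi_0$ in $X$ as $t\to0$, then $T\le T_*$ and $\tilde\Omega(t)$ is congruent to $\Omega(t)$.
\item[\rm(ii)] For $0<t<T_*$, the map $f(t)$ extends holomorphically to $|\zeta|<1/r(t)$, and
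\begin{gather}
\label{eq:an}
|f'(\zeta,t)|\le\frac{Re^{4D(t)}}{(1-r(t)|\zeta|)^2},\\
\label{eq:per}
{\rm length}\,(\partial\Omega(t))\le2\pi R\coth\frac t{2R}.
\end{gather}
Furthermore, with an absolute constant $C$,
\begin{equation}\label{eq:cur}
\max_{\partial\Omega(t)}|R\kappa-1|\le Ce^{-t/R},\qquad 8R\le t<T_* .
\end{equation}
\item[\rm(iii)] One of the following holds.
\begin{itemize}
\item[\rm(a)] $T_*=\infty$, and $\Omega(t)$ tends to a disc in the sense of \eqref{eq:cur}.
\item[\rm(b)] $T_*<8R$. As $t\to T_*$, the maps $f(t)$ converge uniformly in a neighborhood of $\overline\D$ to a function $f_*$ which is univalent in $\D$. Either $f_*$ takes the same value at two points of $\T$ (a double point), or $f_*'$ has a simple zero on $\T$ (a cusp with interior angle $2\pi$).
\end{itemize}
\end{itemize}
\end{Theorem}
The next theorem shows that none of the cases in (iii) can be omitted.
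\begin{Theorem}\label{T2}
\begin{itemize}
\item[\rm(i)] Let $\omega\ne0$ be a finite positive measure with compact support in $(-1,1)$. Then
\begin{equation}\label{eq:Mar}
f_0(\zeta)=\int\frac{\zeta}{1-w\zeta}\,d\omega(w)
\end{equation}
is an embedding, and the solution with $\Omega_0=f_0(\D)$ is global.
\item[\rm(ii)] There is an analytic Jordan domain $\Omega_0$ for which $T_*<\infty$, $f_*$ has a cusp and the curvature blows up. There is another one for which $T_*<\infty$ and $f_*$ has a double point but no cusp.
\end{itemize}
\end{Theorem}

\begin{Remark}
{\rm(i)} By the Kellogg-Warschawski theorem {\rm\cite{Po}}, every Jordan domain of class $C^{1,\gamma}$ with $\gamma>1/q$ is congruent to an admissible $\Omega_0$. The space $X$ for $\phi$ corresponds to $B^{1+1/q}_{q,1}$ for the boundary, which is critical for the scaling $\Omega(t)\mapsto\lambda^{-1}\Omega(\lambda t)$.
\vspace{5pt}
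\newline
{\rm(ii)} By Theorem~$\ref{T1}$, a drop never pinches off and never forms a corner or an outward cusp. In the case {\rm(b)} the supremum of the ratio of arc to chord on $\partial\Omega(t)$ tends to infinity. Indeed, at a cusp $f_*(\zeta_0)$ the points $f_*(\zeta_0e^{\pm i\delta})$ have chord $O(\delta^3)$ and arc comparable to $\delta^2$. Thus the arc-chord condition alone implies the continuation of the solution.
\vspace{5pt}
\newline
{\rm(iii)} The estimates \eqref{eq:an}--\eqref{eq:cur} involve no norm of the initial data. For viscosity $\mu$ and surface tension $\sigma$, the time $8R$ becomes $8\mu R/\sigma$. The rate in \eqref{eq:cur} is that of the slowest mode $e^{\pm2i\theta}$ which deforms the disc in the linearized problem.
\vspace{5pt}
\newline
{\rm(iv)} The examples in Theorem~$\ref{T2}$-{\rm(ii)} are rational solutions of the type studied in {\rm\cite{R2}}, where the passage through a cusp was discovered. We give explicit parameters and a proof in order to show that Theorem~$\ref{T1}$ is sharp.
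\vspace{5pt}
\newline
{\rm(v)} Our argument is restricted to simply connected drops in two dimensions without inertia.
\end{Remark}

The plan of the paper is the following. Section 2 contains the estimates in Besov spaces and the reduction of \eqref{eq:P} to an equation for moments. We prove Theorem~\ref{T1}-(i) in Section 3, Theorem~\ref{T1}-(ii) and (iii) in Section 4, and Theorem~\ref{T2} in Section 5.

\section{Preliminary}
We write $A\preceq B$ if $A\le CB$ with a constant $C$ independent of the functions involved. Integrals over plane domains are taken with respect to area.

Let $\{\varphi_j\}_{j\ge0}$ be the inhomogeneous Littlewood-Paley kernels on $\mathbb R$. Thus $\varphi_j=2^j\varphi(2^j\cdot)$ for $j\ge1$, where $\varphi$ is a Schwartz function with spectrum in $\{1/2\le|\xi|\le2\}$. They act on periodic functions by convolution, and the norm of $B^s_{q,1}(\T)$ is $\sum_j2^{js}\|\varphi_j*\psi\|_{L^q}$. We use the following standard facts (see \cite{ST}). Trigonometric polynomials are dense in $X$, the operator $H$ is bounded on $X$, $X\hookrightarrow C(\T)$, and an equivalent norm on $X$ is
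\begin{equation}\label{eq:diff}
\|\psi\|_X:=\|\psi\|_{L^\infty}+\int_{\mathbb R}\|\triangle_h\psi\|_{L^q}\frac{dh}{|h|^{1+1/q}},
\qquad\triangle_h\psi:=\psi(\cdot+h)-\psi .
\end{equation}
In particular $X$ is a Banach algebra. The Poisson semigroup satisfies
\begin{equation}\label{eq:dy}
\|\varphi_j*\Lambda^me^{-t\Lambda}\psi\|_{L^q}\preceq2^{jm}e^{-c2^jt}\|\varphi_j*\psi\|_{L^q},\qquad j\ge1,\quad m=0,1,
\end{equation}
for some $c>0$. Put $Z_T:=C([0,T];X)\cap L^1(0,T;X^1)$. The first lemma is the periodic form of \cite[Lemma~2.4]{IK}.
\begin{Lemma}\label{L1}
Let $a\ge a_0>0$ and $b\in\mathbb R$ be constants, and let $T\le1$. For $\psi_0\in X$ and $w\in L^1(0,T;X)$, the problem $\partial_t\psi+a\Lambda\psi+b\partial\psi=w$, $\psi(0)=\psi_0$, has a unique solution in $Z_T$, and
$$
\|\psi\|_{Z_T}\le C(a_0,q)\big(\|\psi_0\|_X+\|w\|_{L^1(0,T;X)}\big).
$$
\end{Lemma}
{\bf Proof.} The operator $e^{-tb\partial}$ is a rotation. We apply \eqref{eq:dy} to each block of the Duhamel formula, use $\int_0^\infty2^je^{-ca2^jt}dt\le1/(ca_0)$, and sum over $j$. For the block $j=0$ we use $T\le1$. $\Box$\vspace{7pt}

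Next we use the same gain in the normal variable. For a function $W$ on $\overline\D$, put $W_\rho(\theta):=W(\rho e^{i\theta})$. Let $Y$ be the closure of the polynomials in $\zeta$ and $\bar\zeta$ with respect to
$$
\|W\|_Y:=\sup_{\overline\D}|W|+\int_{\mathbb R}\sup_{0\le\rho\le1}\|\triangle_hW_\rho\|_{L^q}\frac{dh}{|h|^{1+1/q}} .
$$
Define $\Pi W$ on $\T$ by requiring that $E\Pi W$ is the orthogonal projection of $W$ in $L^2(\D)$ onto the harmonic functions. Its Fourier coefficients are $2(|l|+1)\int_0^1\widehat{W_\rho}(l)\rho^{|l|+1}d\rho$, that is,
\begin{equation}\label{eq:Pi}
\Pi W=2\int_0^\infty(\Lambda+1)e^{-y(\Lambda+2)}W_{e^{-y}}\,dy .
\end{equation}
\begin{Lemma}\label{L2}
$Y$ is a Banach algebra, and $E:X\to Y$ and $\Pi:Y\to X$ are bounded.
\end{Lemma}
{\bf Proof.} The first claim follows from the Leibniz rule for $\triangle_h$. The second follows from \eqref{eq:diff} and density, since the Poisson kernel is a probability density. Put $m(h):=\sup_\rho\|\triangle_hW_\rho\|_{L^q}$. Since $\varphi$ has mean zero, \eqref{eq:dy} and \eqref{eq:Pi} give
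$$
\|\varphi_j*\Pi W\|_{L^q}\preceq\sup_\rho\|\varphi_j*W_\rho\|_{L^q}\le\int_{\mathbb R}2^j|\varphi(2^jh)|\,m(h)\,dh,\qquad j\ge1 .
$$
We multiply by $2^{j/q}$ and sum, using $\sum_j2^{j(1+1/q)}|\varphi(2^jh)|\preceq|h|^{-1-1/q}$. The block $j=0$ is bounded by $C\sup|W|$. $\Box$\vspace{7pt}

We call a bounded operator on $X$ {\it negligible} if it is a norm limit of bounded operators each of which vanishes on $e^{il\theta}$ for all but finitely many $l$. A negligible operator $K$ is compact, and for every $\varepsilon>0$,
\begin{equation}\label{eq:neg}
\|K\partial\psi\|_X\le\varepsilon\|\psi\|_{X^1}+C_\varepsilon\|\psi\|_X .
\end{equation}
It remains negligible after composition on the left with any bounded operator. It also remains negligible after composition on the right with $H$ or with multiplication by $a\in X$, as we see by approximating $a$ by trigonometric polynomials.
\begin{Lemma}\label{L3}
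For $a\in X$ and $W\in Y$, the operators $[H,a]$ and $\psi\mapsto\Pi[W\,E\psi]-W_1\psi$ are negligible.
\end{Lemma}
{\bf Proof.} By Lemma~\ref{L2} we may assume that $a$ is a trigonometric polynomial and $W=\zeta^j\bar\zeta^m$. Then $[H,a]e^{il\theta}=0$ for large $|l|$. The second operator maps $e^{il\theta}$ to
$$
\Big(\frac{2(|l+j-m|+1)}{j+m+|l|+|l+j-m|+2}-1\Big)e^{i(l+j-m)\theta}.
$$
The factor in parentheses is $O(1/|l|)$. Hence this operator is the convolution with a function in $L^2(\T)$, followed by multiplication by $e^{i(j-m)\theta}$. It suffices to approximate that function in $L^1(\T)$ by trigonometric polynomials. $\Box$\vspace{7pt}

We turn to the Stokes system. On a smooth Jordan domain the stationary part of \eqref{eq:P} has a smooth solution, which is unique up to rigid motions and depends smoothly on the domain (see \cite{GP}). The next two lemmas are forms of the classical complex variable reduction \cite{CT,CHK,H,R1}.
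\begin{Lemma}\label{L4}
Let $(u,p)$ be such a solution on $\Omega$. There is a real function $A\in C^\infty(\overline\Omega)$ such that $V:=u+\nabla A$ is holomorphic and
\begin{equation}\label{eq:Airy}
\Delta A=-p\quad\mbox{in }\Omega,\qquad A=0,\quad\nabla A=-n/2\quad\mbox{on }\partial\Omega .
\end{equation}
\end{Lemma}
{\bf Proof.} Since $\Sigma$ is symmetric and divergence free and $\Omega$ is simply connected, there is $A$ with $\Sigma_{11}=2A_{22}$, $\Sigma_{22}=2A_{11}$ and $\Sigma_{12}=-2A_{12}$. Taking the trace, we get $\Delta A=-p$. Let $\tau=in$ be the unit tangent and $s$ the arclength. Then $\Sigma n=-2i\partial_s\nabla A$ and $-\kappa n=\partial_s\tau$. After subtracting an affine function from $A$, we have $\nabla A=i\tau/2=-n/2$ and $A=0$ on $\partial\Omega$. Finally,
$$
\partial_1V_1-\partial_2V_2=\tfrac12(\Sigma_{11}-\Sigma_{22})+A_{11}-A_{22}=0,\qquad
\partial_1V_2+\partial_2V_1=\Sigma_{12}+2A_{12}=0,
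$$
and these are the Cauchy-Riemann equations. $\Box$\vspace{7pt}

For a real function $\phi\in X$, put
$$
F:=f[\phi]',\qquad g:=\tfrac12e^{-\phi},\qquad G:=E(g+iHg).
$$
Thus $G$ is holomorphic, $G(0)>0$, and $\re G=1/(2|F|)$ on $\T$. We consider the moment equation
\begin{equation}\label{eq:mom}
\int_\D k\,\partial_t|F|^2=-\int_\D\zeta G\,k'\,|F|^2\qquad\mbox{for all polynomials }k=k(\zeta).
\end{equation}
By approximation, \eqref{eq:mom} extends to all holomorphic $k$ with bounded derivative.
\begin{Lemma}\label{L5}
{\rm(i)} Let $\Omega(t)$ be a smooth solution on $[t_0,T)$. Any Riemann map of $\Omega(t_0)$ can be continued to a smooth family of Riemann maps $f(t)$ of $\Omega(t)$ such that $\phi=\log|f'|$ satisfies \eqref{eq:mom}.

\noindent{\rm(ii)} If $\phi$ is smooth, satisfies \eqref{eq:mom}, and $f[\phi(t)]$ is an embedding for each $t$, then $f[\phi(t)](\D)$ is a smooth solution.
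\end{Lemma}
{\bf Proof.} Let $f(t)$ be any smooth family of embeddings, and suppose that at some time
\begin{equation}\label{eq:LK}
\partial_tf=\zeta f'G+V\circ f,
\end{equation}
where $V$ is given by Lemma~\ref{L4} for $\Omega=f(\D)$. Since $n=\zeta f'/|f'|$, the normal velocity at that time is $1/2+V\cdot n=u\cdot n$. For $h:=k\circ f^{-1}$ we have $\int_\Omega\nabla A\cdot\nabla h=0$, because $h$ is harmonic and $A=0$ on $\partial\Omega$. Hence
$$
\frac d{dt}\int_\Omega h=\int_\Omega(\partial_th+u\cdot\nabla h)=\int_\Omega(\partial_th+Vh').
$$
By \eqref{eq:LK}, $(\partial_th+Vh')\circ f=-\zeta Gk'$. Thus \eqref{eq:LK} implies \eqref{eq:mom} at the same time.

To prove (i), let $z(t)$ solve $\dot z=V(z,t)$ with $z(t_0)=f(0,t_0)$. It never reaches the boundary, since $V\cdot n<v_n$ there. Take a smooth family of Riemann maps with $f(0,t)=z(t)$. Then $(\partial_tf-V\circ f)/(\zeta f')$ is holomorphic in $\D$, and its real part on $\T$ is $1/(2|f'|)$. After a time dependent rotation of $\zeta$ it is real at the origin, and \eqref{eq:LK} holds.

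To prove (ii), fix $t$ and let $\dot f$ be the right hand side of \eqref{eq:LK}. We apply the first paragraph to the family $f+\varepsilon\dot f$ at $\varepsilon=0$ and subtract the result from \eqref{eq:mom}. The function $Q:=(\partial_tf-\dot f)'/f'$ then satisfies $\int_\D k\,(\re Q)|F|^2=0$ for all $k$. Taking $k=Q$, we find $\re Q=0$. Hence $\partial_tf-\dot f=ic_1f+c_2$ with $c_1\in\mathbb R$ and $c_2\in\mathbb C$. Adding this rigid motion to $u$, we obtain $v_n=u\cdot n$. $\Box$

\section{Existence of local-in-time solutions and Smoothing effect}
This section is devoted to Theorem~\ref{T1}-(i). We first write \eqref{eq:mom} as a quasilinear equation on $\T$. If $\re k=E\psi$, then $\re(\zeta Gk')=Eg\,E\Lambda\psi+EHg\,E\partial\psi$. The pairing $\int_\D E\psi\,E\chi$ is nondegenerate, and with respect to it $\Lambda$ is symmetric and $\partial$ is antisymmetric. Therefore, with $W:=|F|^2=e^{2E\phi}$, the equation \eqref{eq:mom} is equivalent to
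\begin{equation}\label{eq:cons}
\partial_tM(\phi)+\partial N(\phi)=0,
\end{equation}
where
$$
M(\phi):=\Pi W,\qquad N(\phi):=H\Pi[W\,Eg]-\Pi[W\,EHg].
$$
By Lemma~\ref{L2}, $M$ and $N$ are real analytic maps of the real space $X$ into itself. They commute with rotations, so $\partial N(\phi)=N'(\phi)\partial\phi$ for $\phi\in X^1$, where $N'$ is the Fr\'echet derivative.
\begin{Lemma}\label{L6}
For every real $\phi\in X$ the operator $M'(\phi)$ is invertible on $X$, and
$$
\mathcal A(\phi):=M'(\phi)^{-1}N'(\phi)=gH-(Hg)+K(\phi),
$$
where $K(\phi)$ is negligible.
\end{Lemma}
{\bf Proof.} We have $M'(\phi)\psi=2\Pi[W\,E\psi]$ and
$$
N'(\phi)\psi=H\Pi\big[2W\,Eg\,E\psi-W\,E(g\psi)\big]-\Pi\big[2W\,EHg\,E\psi-W\,EH(g\psi)\big].
$$
Put $B:=gH-(Hg)$. By Lemma~\ref{L3},
$$
M'(\phi)=2e^{2\phi}+K_1,\qquad N'(\phi)=2e^{2\phi}B+K_2,
$$
with $K_1$ and $K_2$ negligible. In particular $M'(\phi)$ is a Fredholm operator of index zero. If $M'(\phi)\psi=0$, then $\int_\D W|E\psi|^2=0$, so $\psi=0$. Thus $M'(\phi)$ is invertible, and $\mathcal A(\phi)-B=M'(\phi)^{-1}(K_2-K_1B)$ is negligible. $\Box$\vspace{7pt}

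Hence $\mathcal A$ is a smooth map from $X$ to the bounded operators on $X$, and \eqref{eq:cons} is equivalent to
\begin{equation}\label{eq:ql}
\partial_t\phi+\mathcal A(\phi)\partial\phi=0 .
\end{equation}
Any solution in $Z_T$ has $\partial_t\phi\in L^1(0,T;X)$.
\begin{Proposition}\label{P1}
Let $\phi_*\in X$ be real. There are $T_0,C_0>0$ such that, for $T\le T_0$, $\psi_0\in X$ and $w\in L^1(0,T;X)$, the problem
\begin{equation}\label{eq:lin}
\partial_t\psi+\mathcal A(\phi_*)\partial\psi=w,\qquad\psi(0)=\psi_0,
\end{equation}
has a unique solution in $Z_T$, and
$\|\psi\|_{Z_T}\le C_0(\|\psi_0\|_X+\|w\|_{L^1(0,T;X)})$.
\end{Proposition}
{\bf Proof.} By Lemma~\ref{L1} and the method of continuity, it suffices to prove the estimate, uniformly in $\lambda\in[0,1]$, for the operator
$$
(1-\lambda)\Lambda+\lambda\mathcal A(\phi_*)\partial=L+\lambda K\partial,\qquad L:=a\Lambda+b\partial .
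$$
Here $a=1-\lambda+\lambda g\ge\min\{1,\min g\}>0$ and $b=-\lambda Hg$, with $g$ and $K$ evaluated at $\phi_*$.

Take $\eta\in C_0^\infty(-2,2)$ with $\eta=1$ on $[-1,1]$, and put $\eta_{\delta,\theta_0}:=\eta((\cdot-\theta_0)/\delta)$. By \eqref{eq:diff} these functions are bounded in $X$ for $0<\delta<1$. We claim that
\begin{equation}\label{eq:loc}
\lim_{\delta\to0}\sup_{\theta_0}\|\eta_{\delta,\theta_0}(v-v(\theta_0))\|_X=0,\qquad v\in X .
\end{equation}
If $v$ is smooth, the function in \eqref{eq:loc} has bounded derivative and is supported in an arc of length $4\delta$. Its differences are then $O(\delta^{1/q}\min\{|h|,\delta\})$ in $L^q$, and its norm is $O(\delta)$. The general case follows by density.

Let $\{\chi_j\}$ be a finite smooth partition of unity with ${\rm supp}\,\chi_j\subset[\theta_j-\delta,\theta_j+\delta]$. Put $\eta_j:=\eta_{\delta,\theta_j}$ and $L_j:=a(\theta_j)\Lambda+b(\theta_j)\partial$. Then
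\begin{align*}
(\partial_t+L_j)(\chi_j\psi)&=\chi_j(w-\lambda K\partial\psi)-\eta_j(L-L_j)(\chi_j\psi)\\
&\quad+[L_j,\chi_j]\psi+\eta_j[L-L_j,\chi_j]\psi .
\end{align*}
The commutators are bounded on $X$. Indeed, $[\Lambda,e^{il\theta}]$ is the sum of $il\,e^{il\theta}H$ and an operator acting only on the frequencies in $[-|l|,|l|]$. Its norm therefore grows at most polynomially in $l$, while $\chi_j$ is smooth. We apply Lemma~\ref{L1} to $\chi_j\psi$. By \eqref{eq:loc} we can fix $\delta$ so that, for each $j$, the second term on the right hand side is absorbed. Summing over $j$, we obtain
$$
\|\psi\|_{Z_T}\le C\big(\|\psi_0\|_X+\|w\|_{L^1(0,T;X)}+\|K\partial\psi\|_{L^1(0,T;X)}+T\|\psi\|_{Z_T}\big).
$$
We conclude by using \eqref{eq:neg} with a small $\varepsilon$ and then taking $T_0$ small. $\Box$

\begin{Proposition}\label{P2}
Let $\phi_*\in X$ be real. There is $T>0$ such that, for all real $\phi_0$ near $\phi_*$ in $X$, the equation \eqref{eq:ql} has a solution $\phi\in Z_T$ with $\phi(0)=\phi_0$, which depends continuously on $\phi_0$. Solutions are unique in $Z_{T'}$ for every $T'>0$.
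\end{Proposition}
{\bf Proof.} Let $v$ solve \eqref{eq:lin} with $\psi_0=\phi_*$ and $w=0$. Given a small $\delta>0$, choose $T\le T_0$ so that
$$
\sup_{t\le T}\|v(t)-\phi_*\|_X+\|v\|_{L^1(0,T;X^1)}\le\delta .
$$
Let $\mathfrak X$ be the set of real $\phi\in Z_T$ with $\|\phi-v\|_{Z_T}\le\delta$. For $\phi\in\mathfrak X$, let $\Psi(\phi)$ solve \eqref{eq:lin} with $\psi_0=\phi_0$ and $w=(\mathcal A(\phi_*)-\mathcal A(\phi))\partial\phi$. Since $\mathcal A$ is Lipschitz near $\phi_*$, Proposition~\ref{P1} yields
$$
\|\Psi(\phi)-v\|_{Z_T}\le C_0\|\phi_0-\phi_*\|_X+C\delta^2,\qquad
\|\Psi(\phi)-\Psi(\tilde\phi)\|_{Z_T}\le C\delta\|\phi-\tilde\phi\|_{Z_T}.
$$
If $C\delta\le1/2$ and $C_0\|\phi_0-\phi_*\|_X\le\delta/2$, then $\Psi$ is a contraction on $\mathfrak X$, and its fixed point is Lipschitz in $\phi_0$. Any solution with initial value $\phi_*$ lies in $\mathfrak X$ when $T$ is small. Applying this at the last time up to which two solutions agree, we get the uniqueness. $\Box$\vspace{7pt}

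Let $\phi\in Z_T$ be a solution of \eqref{eq:ql}. Define the Loewner flow $\Phi_{s,t}:\D\to\D$, $0\le s\le t\le T$, by
\begin{equation}\label{eq:flow}
\partial_t\Phi_{s,t}=-\Phi_{s,t}\,G(\Phi_{s,t},t),\qquad\Phi_{s,s}(\zeta)=\zeta,
\end{equation}
and put $\Phi_t:=\Phi_{0,t}$. Since $\re G\ge c_0:=\min_{\T\times[0,T]}g>0$, the flow is well defined and holomorphic, and $|\Phi_t|\le e^{-c_0t}$. We say that a finite positive measure $\mu$ on $\D$ {\it represents} $F$ if
\begin{equation}\label{eq:rep}
\int_\D k|F|^2=\int k\,d\mu
\end{equation}
for all $k$ which are holomorphic in $\D$ and continuous on $\overline\D$. The measure with density $|F|^2$ is one example. The passage from \eqref{eq:rep} to \eqref{eq:F} below is a classical device in the theory of quadrature domains (see \cite{AS}).
\begin{Proposition}\label{P3}
If $\mu_0$ represents $F(0)$, then its image $\mu_t$ under $\Phi_t$ represents $F(t)$, and
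\begin{equation}\label{eq:F}
F(\zeta,t)=\frac1\pi\int\frac{d\mu_t(w)}{\overline{F(w,t)}\,(1-\zeta\bar w)^2}.
\end{equation}
\end{Proposition}
{\bf Proof.} We have $\sup_\D|(\zeta G)'|\preceq\|g\|_{X^1}$, which is integrable in time because $\phi\in Z_T$. Hence the derivatives $\Phi_{s,t}'$ are uniformly bounded on $\D$. Fix $t$ and a polynomial $k$, and put $k_s:=k\circ\Phi_{s,t}$. Then $k_s'$ is bounded and $\partial_sk_s=\zeta G(s)k_s'$. By \eqref{eq:mom}, the absolutely continuous function $s\mapsto\int_\D k_s|F(s)|^2$ has derivative zero. Therefore
$$
\int_\D k|F(t)|^2=\int_\D(k\circ\Phi_t)|F(0)|^2=\int k\,d\mu_t,
$$
and uniform approximation gives the first claim. Now take $k(w)=F(w,t)^{-1}(1-\bar\zeta w)^{-2}$ in \eqref{eq:rep}. By the reproducing property of the Bergman kernel, the left hand side equals $\pi\overline{F(\zeta,t)}$. This proves \eqref{eq:F}. $\Box$\vspace{7pt}

\noindent
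{\bf Proof of Theorem~\ref{T1}-(i).}
Let $T_*$ be the supremum of those $T$ for which \eqref{eq:ql} has a solution $\phi\in Z_T$ such that $\phi(0)=\phi_0$ and $f[\phi(t)]$ is an embedding for $t\le T$. Embeddings are stable under small $C^1$ perturbations, so $T_*>0$ by Proposition~\ref{P2}.

Let $T<T_*$. By \eqref{eq:F}, $F(t)$ extends holomorphically to $|\zeta|<e^{c_0t}$, with bounds locally uniform in $t\in(0,T]$. By interpolation, $\phi\in C((0,T];X^m)$ for all $m$. The map $\phi\mapsto\mathcal A(\phi)\partial\phi$ is smooth from $X^1$ to $X$ and commutes with rotations. Differentiating with respect to the angle of rotation, we see that it is smooth from $X^{m+1}$ to $X^m$. Hence $\phi\in C^\infty(\T\times(0,T_*))$ by \eqref{eq:ql}, and $\Omega(t)$ is a smooth solution by Lemma~\ref{L5}-(ii).

Let $\tilde\Omega(t)$ be as in the statement. For $s>0$, Lemma~\ref{L5}-(i) gives a smooth solution $\phi^s$ of \eqref{eq:ql} on $[s,T)$ such that $\phi^s(s)=\log|\tilde f'(s)|$ and $f[\phi^s(t)](\D)$ is congruent to $\tilde\Omega(t)$. By Proposition~\ref{P2}, $\phi^s(t_0)\to\phi(t_0)$ in $X$ as $s\to0$, for every small $t_0>0$. Thus $\tilde\Omega(t_0)$ is congruent to $\Omega(t_0)$. We apply Lemma~\ref{L5}-(i) again from $t_0$, with the Riemann map corresponding to $\phi(t_0)$. The uniqueness in Proposition~\ref{P2} then gives $T\le T_*$ and the congruence for all $t\in[t_0,T)$. $\Box$

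\section{Uniform estimates and Asymptotic behavior}
Here we prove the assertions (ii) and (iii) of Theorem~\ref{T1}. Taking $k=1$ in \eqref{eq:mom}, we have
\begin{equation}\label{eq:area}
\int_\D|F(t)|^2=\pi R^2,\qquad0\le t<T_* .
\end{equation}
The bound $|\Phi_t|\le e^{-c_0t}$ depends on the solution. The main step is to replace it by a bound which does not.
\begin{Proposition}\label{P4}
For $0<t<T_*$ and $\zeta\in\D$, we have $|\Phi_t(\zeta)|\le r(t)$.
\end{Proposition}
{\bf Proof.} Let $\zeta\ne0$, and put $\rho(t):=|\Phi_t(\zeta)|$ and $d(t):=\log\frac{1+\rho}{1-\rho}$. Fix $t$, and rotate the variable so that $\Phi_t(\zeta)=\rho$. By \eqref{eq:flow} and the Poisson formula,
$$
-\dot d=\frac{2\rho}{1-\rho^2}\re G(\rho)=\frac1{2\pi}\int_0^{2\pi}\frac{\rho}{|1-\rho e^{i\theta}|^2}\frac{d\theta}{|F(e^{i\theta})|}.
$$
Since $\partial_x\big(x|1-xe^{i\theta}|^{-2}\big)=(1-x^2)|1-xe^{i\theta}|^{-4}$, this gives
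$$
-\dot d=\int_0^\rho\frac1{2\pi}\int_0^{2\pi}\frac{1-x^2}{|1-xe^{i\theta}|^2}\,\Big|\frac1{(1-xe^{i\theta})^2F(e^{i\theta})}\Big|\,d\theta\,dx .
$$
The function $F$ has no zero in $\overline\D$. So the inner integral is the Poisson integral at $x$ of the modulus of a holomorphic function, and it is at least $(1-x^2)^{-2}|F(x)|^{-1}$. Putting $x=\tanh(y/2)$ and $c(y):=(1-x^2)|F(x)|$, we obtain
\begin{equation}\label{eq:dd}
-\dot d\ge\frac12\int_0^d\frac{dy}{c(y)} .
\end{equation}
We claim that
\begin{equation}\label{eq:c}
c(y)\le R,\qquad\int_{\mathbb R}c(y)^2\,dy\le4R^2 .
\end{equation}
The first inequality follows from \eqref{eq:area}, the Bergman reproducing formula and the Schwarz inequality. For the second, put $\tilde F(z):=\frac d{dz}f(\tanh(z/2))$ in the strip $|\im z|<\pi/2$, so that $c=2|\tilde F|$ on $\mathbb R$. The function $|\tilde F|^2$ is subharmonic and decays exponentially as $|\re z|\to\infty$. Hence $I(s):=\int_{\mathbb R}|\tilde F(y+is)|^2dy$ is convex, and
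$$
\pi I(0)\le\int_{-\pi/2}^{\pi/2}I(s)\,ds=\pi R^2 .
$$
This proves \eqref{eq:c}.

By the H\"older inequality, $d\le(\int_0^dc^{-1})^{2/3}(\int_0^dc^2)^{1/3}$. Together with \eqref{eq:dd} and \eqref{eq:c}, this yields
$$
-\dot d\ge\max\Big\{\frac{d^{3/2}}{4R},\ \frac d{2R}\Big\}.
$$
The first bound gives $d(t)^{-1/2}\ge t/(8R)$, whatever the value of $d(0)$. The second gives $d(t)\le d(4R)e^{-(t-4R)/(2R)}$ for $t\ge4R$. Therefore $d(t)\le D(t)$. $\Box$\vspace{7pt}

Let $\mu_0$ be the measure with density $|F(0)|^2$, and put $\nu_t:=\mu_t/(\pi R^2)$. By Propositions~\ref{P3} and \ref{P4}, $\nu_t$ is a probability measure on $\{|w|\le r(t)\}$, and
\begin{equation}\label{eq:Fnu}
F(\zeta,t)=R^2\int\frac{d\nu_t(w)}{\overline{F(w,t)}\,(1-\zeta\bar w)^2}.
\end{equation}
To use this formula we need a lower bound for $|F|$ on the support of $\nu_t$. In the next lemma the time is fixed and omitted.
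\begin{Lemma}\label{L7}
{\rm(i)} $|F(w)|\ge Re^{-4D}$ for $|w|\le r$.

\noindent{\rm(ii)} If $r\le0.28$, then there are absolute constants $c_1,C>0$ such that $\re F\ge c_1R$ on $\overline\D$ and $|F(w)-R|\le CRr^2$ for $|w|\le r$.
\end{Lemma}
{\bf Proof.} We take $k=\log F$ in \eqref{eq:rep}. By \eqref{eq:area} and the convexity of $x\log x$,
$$
\int\log|F|^2\,d\nu=\frac1{\pi R^2}\int_\D|F|^2\log|F|^2\ge\log R^2 .
$$
Hence
\begin{equation}\label{eq:max}
\max_{|w|\le r}|F(w)|\ge R .
\end{equation}
The Koebe distortion theorem \cite{Po} states that
$$
\frac{1-r}{(1+r)^3}\le\Big|\frac{F(w)}{F(0)}\Big|\le\frac{1+r}{(1-r)^3},\qquad|w|\le r .
$$
Since $(1+r)/(1-r)=e^D$, this and \eqref{eq:max} give (i).

For (ii), we may divide $F$ by $R$ and assume $R=1$. Write $F=\sum b_j\zeta^j$, so that $\sum|b_j|^2/(j+1)=1$ and $0<b_0\le1$. Put
$$
\varepsilon:=\sum_{j\ge1}(j+1)r^{2j}=(1-r^2)^{-2}-1<1/5 .
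$$
By the Schwarz inequality, $|F(w)-b_0|\le\sqrt{(1-b_0^2)\varepsilon}$ for $|w|\le r$. Then \eqref{eq:max} implies $b_0\ge(1-\varepsilon)/(1+\varepsilon)$, and so
$$
|F(w)/b_0-1|\le\frac{2\varepsilon}{1-\varepsilon}\le\frac12,\qquad|w|\le r .
$$
This proves $|F(w)-1|\le Cr^2$. It also shows that, for $|\zeta|\le1$, the integrand in \eqref{eq:Fnu} has modulus at least $1/3$, and that its argument is at most $\pi/6+2\arcsin0.28<\pi/2$ in absolute value. Thus $\re F\ge c_1$. $\Box$\vspace{7pt}

\noindent
{\bf Proof of Theorem~\ref{T1}-(ii).}
The holomorphic extension and \eqref{eq:an} follow from \eqref{eq:Fnu} and Lemma~\ref{L7}-(i).

If $t\ge8R$, then $r\le2e^{-2}<0.28$. Put $m:=\int\bar w\,d\nu_t$, so that $|m|\le r$. By \eqref{eq:Fnu} and Lemma~\ref{L7}-(ii),
$$
F(\zeta)/R=1+2m\zeta+O(r^2),\qquad|\zeta|\le2,
$$
with an absolute constant. By the Cauchy estimates we have, on $\T$,
$$
R\kappa=\frac R{|F|}\re\Big(1+\frac{\zeta F'}F\Big)=\big(1-2\re(m\zeta)\big)\big(1+2\re(m\zeta)\big)+O(r^2)=1+O(r^2).
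$$
Since $r^2\preceq e^{-t/R}$, this proves \eqref{eq:cur}.

Let $\ell(t)$ be the length of $\partial\Omega(t)$, and let $e(u)$ be the symmetric part of $\nabla u$. Then
$$
\dot\ell=\int_{\partial\Omega}\kappa\,u\cdot n\,ds=-2\int_\Omega|e(u)|^2 .
$$
By Lemma~\ref{L4}, $-e(u)$ is the trace free part of $\nabla^2A$, and hence $2|e(u)|^2=p^2-4\det\nabla^2A$. It follows from \eqref{eq:Airy} that
$$
\int_\Omega\det\nabla^2A=\frac18\int_{\partial\Omega}\kappa\,ds=\frac\pi4,\qquad\int_\Omega p=\frac\ell2 .
$$
Therefore
$$
\dot\ell=\pi-\int_\Omega p^2\le\pi-\frac{\ell^2}{4\pi R^2}.
$$
The function $2\pi R\coth(t/2R)$ satisfies the corresponding equation and is infinite at $t=0$. This gives \eqref{eq:per}. $\Box$\vspace{7pt}

\noindent
{\bf Proof of Theorem~\ref{T1}-(iii).}
Assume that $T_*<\infty$. We first show that the moments converge. Since $\re G>0$ and $G(0)>0$, the Herglotz formula gives $|G(w)|\le\big(\frac{1+|w|}{1-|w|}\big)^2\re G(w)$. Hence
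$$
|\partial_t\Phi_t(\zeta)|\le-\Big(\frac{1+|\zeta|}{1-|\zeta|}\Big)^2\partial_t|\Phi_t(\zeta)|,
$$
so $\Phi_t(\zeta)$ has a limit as $t\to T_*$ for each $\zeta\in\D$. By Proposition~\ref{P3} and dominated convergence, $\int_\D k|F(t)|^2$ converges for every $k$ as in \eqref{eq:rep}.

By \eqref{eq:an}, the functions $F(t)$ with $t$ near $T_*$ form a normal family in a neighborhood of $\overline\D$. Let $F_1$ and $F_2$ be two limit functions as $t\to T_*$. By Lemma~\ref{L7}-(i) they are positive at the origin. By the Hurwitz theorem they have no zeros in $\D$, and their primitives are univalent there. Moreover
$$
\int_\D k\,(|F_1|^2-|F_2|^2)=0
$$
for all $k$ as above. We choose $k(\zeta)=\log(F_1/F_2)(\rho\zeta)$, take the real part, and let $\rho\to1$. The functions $\log|F_j|$ have only finitely many logarithmic singularities near $\overline\D$, so $\re k$ converges in $L^1(\D)$. We obtain
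$$
\int_\D(\log|F_1|-\log|F_2|)(|F_1|^2-|F_2|^2)=0,
$$
and thus $F_1=F_2$. Hence $f(t)$ converges near $\overline\D$ to a function $f_*$ which is univalent in $\D$.

Suppose that $f_*$ is an embedding. Then $\phi(t)$ converges in $C^\infty(\T)$ as $t\to T_*$. By Proposition~\ref{P2} the solution continues beyond $T_*$ as a family of embeddings, which contradicts the definition of $T_*$. So $f_*$ is not an embedding. It is an open map near $\overline\D$ and is injective in $\D$, so no point of $\D$ has the same image as a point of $\T$. Therefore $f_*$ has a double point or a critical point on $\T$. At a critical point $f_*''\ne0$, since otherwise $f_*$ would multiply angles by at least three and could not be injective in $\D$.

Finally, if $T_*\ge8R$, then $r(t)\le0.28$ for $t$ near $T_*$, and $\re f_*'\ge c_1R$ on $\overline\D$ by Lemma~\ref{L7}-(ii). Integrating along segments, we see that $f_*$ is an embedding, which is impossible. Thus $T_*<8R$, and Theorem~\ref{T1} follows. $\Box$

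\section{Global solutions and Self-contact}
It remains to prove Theorem~\ref{T2}. We use two simple facts. First, if $F(\zeta)=\int(1-\zeta\bar w)^{-2}d\omega(w)$ for a compactly supported positive measure $\omega$ on $\D$, then the reproducing formula gives
\begin{equation}\label{eq:quad}
\int_\D k|F|^2=\pi\int kF\,d\omega .
\end{equation}
Second, by \eqref{eq:mom} and uniqueness, $\phi(t)$ inherits the rotation and reflection symmetries of $\phi_0$. On a diameter which is an axis of symmetry, $F$ and $G$ are real and positive, and $\Phi_t$ maps each half of this diameter into itself.
\vspace{7pt}

\noindent
{\bf Proof of Theorem~\ref{T2}-(i).}
Let ${\rm supp}\,\omega\subset[-c,c]$ with $c<1$. For $\zeta_1,\zeta_2\in\overline\D$,
$$
\frac{f_0(\zeta_1)-f_0(\zeta_2)}{\zeta_1-\zeta_2}=\int\frac{d\omega(w)}{(1-w\zeta_1)(1-w\zeta_2)},
$$
where the left hand side means $f_0'(\zeta_1)$ if $\zeta_1=\zeta_2$. As $w$ runs over $[-c,c]$, the argument of $1-w\zeta_j$ varies by $\big|\arg\frac{1+c\zeta_j}{1-c\zeta_j}\big|<\pi/2$. So the integrand lies in an open half-plane whose boundary passes through the origin, and the integral is not zero. By this classical argument $f_0$ is an embedding.

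By \eqref{eq:quad}, $F(0)$ is represented by a measure on $[-c,c]$. By symmetry $\mu_t$ is also supported in $[-c,c]$. Then \eqref{eq:F} shows that $f(t)$ has the form \eqref{eq:Mar} with a positive measure on $[-c,c]$ of mass $F(0,t)\le R$. If $T_*<\infty$, then $f_*$ has the same form and is an embedding. This contradicts Theorem~\ref{T1}-(iii). $\Box$\vspace{7pt}

\noindent
{\bf Proof of Theorem~\ref{T2}-(ii).}
We consider the maps
\begin{equation}\label{eq:ex}
f(\zeta)=\lambda\zeta\,\frac{1+\beta\zeta^7}{1+\alpha\zeta^7},\qquad\lambda>0,\quad0<\beta<\alpha<1 .
\end{equation}
We first decide when they are embeddings. We have
$$
\im f(e^{i\theta})=\frac{\lambda S(\theta)}{|1+\alpha e^{7i\theta}|^2},\qquad
S(\theta):=(1+\alpha\beta)\sin\theta+\beta\sin8\theta-\alpha\sin6\theta .
$$
Write $S=S_0\theta+S_1\theta^3+S_2\theta^5+O(\theta^7)$. Then
$$
S_0=1+\alpha\beta+8\beta-6\alpha,\qquad S_1=35\alpha-84\beta-S_0/6,\qquad f'(1)=\frac{\lambda S_0}{(1+\alpha)^2}.
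$$
On the arc $0<\theta<\pi/7$ we have $\partial_\theta|f|>0$ and $\theta-\pi/2<\arg f<\theta$. Moreover $f'(e^{i\pi/7})>0$. By symmetry, $f$ has a critical point on $\T$ if and only if $S_0=0$. If $S>0$ on this arc, then the arc is mapped injectively into the sector $0<\arg z<\pi/7$. In that case $f$ is injective on $\T$ by symmetry, and on $\overline\D$ by the argument principle. On the other hand, $S(\pi/7)>0$, and a zero of $S$ on the arc gives a double point. Thus
\begin{equation}\label{eq:emb}
f\mbox{ is an embedding}\iff S_0>0\ \mbox{ and }\ S>0\mbox{ on }(0,\pi/7].
\end{equation}

Next we determine the evolution. Let $w_1,\dots,w_7$ be the roots of $w^7=-\alpha$. Then
$$
f'(\zeta)=\frac{\lambda\beta}\alpha+\frac{\lambda(\alpha-\beta)}{7\alpha}\sum_{j=1}^7\frac1{(1-\zeta\bar w_j)^2}.
$$
If $f$ is an embedding, then by \eqref{eq:quad} the function $f'$ is represented by the mass $\pi\lambda^2\beta/\alpha$ at the origin and seven equal masses at the points $w_j$. These points lie on axes of symmetry. By Proposition~\ref{P3} the solution keeps the form \eqref{eq:ex}, with $\alpha(t)=|\Phi_t(w_1)|^7$, and $\lambda^2\beta/\alpha$ is constant. The function $\alpha(t)$ is continuous and decreasing, and it tends to zero if $T_*=\infty$. The area equals $\pi\lambda^2(1+(\alpha-\beta)^2Q(\alpha))$, where $Q(\alpha):=(8-\alpha^2)/(1-\alpha^2)^2$. Hence
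\begin{equation}\label{eq:J}
1+(\alpha-\beta)^2Q(\alpha)=J\beta/\alpha
\end{equation}
with a constant $J>1$. This equation has a unique root $\beta=\beta(\alpha,J)$ in $(0,\alpha)$. The root is smooth in $(\alpha,J)$ and strictly decreasing in $J$.

Take $J=104/27$ and $\alpha=2/5+h$. Inserting
$$
Q=\frac{100}9+\frac{26500}{1323}h+\frac{491875}{9261}h^2+O(h^3)
$$
into \eqref{eq:J}, we find
$$
\beta=\frac16+\frac{25}{36}h+\frac{1375}{1512}h^2+O(h^3).
$$
Consequently
\begin{equation}\label{eq:S}
\frac{S(\theta)}\theta=\frac{25}3h^2-\frac{70}3h\theta^2+\frac{98}5\theta^4+O\big((|h|+\theta^2)^3\big).
\end{equation}
The quadratic form in $(h,\theta^2)$ is positive definite, since $4900/9<1960/3$. For $h=0$ we have $S(0)=S'(0)=0$ and
$$
S''+S=84\Big(\frac{\sin6\theta}6-\frac{\sin8\theta}8\Big)>0,\qquad0<\theta\le\pi/7 .
$$
Hence $S(\theta)=\int_0^\theta\sin(\theta-x)(S''+S)(x)\,dx>0$ on this interval. By \eqref{eq:emb}, \eqref{eq:S} and continuity, there is $h_1>0$ such that $f$ is an embedding for $0<h\le h_1$, while $f'(1)=0$ for $h=0$.

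Consider the solution starting from $h=h_1$. It cannot reach $\alpha=2/5$ before $T_*$, so $T_*<\infty$. Since $f_*$ is not an embedding, $\alpha(t)\to2/5$ as $t\to T_*$. Thus $f_*$ has a cusp at $\zeta=1$. Since $f_*''(1)\ne0$, the curvature $(f'(1)+f''(1))/f'(1)^2$ at this point blows up.

Finally, take $J$ slightly larger than $104/27$ and start from the same value $\alpha=2/5+h_1$, so that the initial map is still an embedding. Now $S_0<0$ at $\alpha=2/5$. Hence $T_*<\infty$, and $\alpha(t)$ tends to some $\alpha_*>2/5$. By \eqref{eq:emb}, the limit map satisfies $S\ge0$ on $(0,\pi/7]$. If it had $S_0=0$, then
$$
S_1=\frac{7(5\alpha_*-2)(\alpha_*-6)}{\alpha_*+8}<0,
$$
which is impossible. So $f_*$ has no cusp, and it has a double point by Theorem~\ref{T1}-(iii). $\Box$

\end{document}
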